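\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\cN}{{\cal N}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cF}{{\cal F}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{{\bf 1}}

\begin{document}

\title{Dynamical Borel-Cantelli lemmas\\ for critical orbits of quadratic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f_a(x)=a-x^2$. Avila and Moreira proved Sinai's conjecture that, for
almost every non-regular parameter $a$, the critical orbit returns to the
critical point at a polynomial rate. We find the exact rate. If $\delta_n$
decreases to zero, then for almost every non-regular $a$ the inequality
$|f_a^n(0)|<\delta_n$ has infinitely many solutions if and only if
$\sum\delta_n=\infty$. This follows from a quantitative Borel-Cantelli lemma
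for the visits of the critical orbit to an arbitrary sequence of intervals.
We also obtain an almost sure invariance principle along the critical orbit
for almost every non-regular parameter.
\end{abstract}

\section{Introduction}

Let $f_a(x)=a-x^2$, $1\le a\le 2$, be the real quadratic family, and let
$$
   c_n(a):=f_a^n(0)
$$
be the orbit of the critical point. The interval $[c_2,c_1]\subset[-2,2]$ is
invariant. We write $|E|$ for the Lebesgue measure of a set $E$.
\medskip

\noindent{\bf Definition}. A parameter $a$ is {\sl regular} if $f_a$ has a
hyperbolic attracting cycle. The set of all other parameters is denoted by
$\cN$.
\medskip

Jakobson \cite{Ja} showed that $|\cN|>0$, and Lyubich \cite{Ly} showed that
for a.e.~$a\in\cN$ the map $f_a$ has an absolutely continuous invariant
probability measure $\mu_a$. The finer properties of $f_a$ depend on how
closely $c_n(a)$ returns to zero. The following theorem settled a conjecture
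of Sinai.

\begin{theorem}[\cite{AM1}]\label{tmAM}
For a.e.~$a\in\cN$ the derivative $|(f_a^n)'(a)|$ grows exponentially, and the
inequality $|c_n(a)|<n^{-\gamma}$ has finitely many solutions if $\gamma>1$ and
infinitely many if $\gamma<1$.
\end{theorem}

The case $\gamma=1$ was reached by Bylund, using parameter exclusion. Below
$\log^*n$ is the number of logarithms needed to bring $n$ down to at most $1$.

\begin{theorem}[\cite{By}]\label{tmBy}
There is a $\tau\in(0,1)$ with the following property. If $\delta_n$ is
non-increasing, is bounded below by a power of $n$, and
$$
   \sum_n\frac{\delta_n}{\log n}\,\tau^{(\log^*n)^3}=\infty\,,
$$
then for a.e.~$a\in\cN$ one has $|c_n(a)|<\delta_n$ infinitely often.
\end{theorem}

If the $c_n$ were independent random points, the Borel-Cantelli lemma would
give the criterion $\sum\delta_n=\infty$. As far as we know, it has remained
open whether this criterion holds for the critical orbit. For instance,
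neither theorem decides the case $\delta_n=1/(n\log n)$. The purpose of this
paper is to prove that it does hold.

We recall how such statements are proved for a single map $T$ with an invariant
probability measure $\mu$. Given target sets $A_n$, put
$$
   R_{mn}:=\mu(T^{-m}A_m\cap T^{-n}A_n)-\mu(A_m)\mu(A_n)\,.
$$
The number of $n\le N$ with $T^nx\in A_n$ is almost surely asymptotic to
$\sum_{n\le N}\mu(A_n)$, provided that this sum diverges and the following
condition of Schmidt and Sprind\v zuk \cite{Sp} is met.
\medskip

\noindent{\bf (SP)} \ $\sum_{m,n=M}^NR_{mn}\le C\sum_{n=M}^N\mu(A_n)$ whenever
$M\le N$.

\begin{theorem}[\cite{CK}]
For a Gibbs measure on a mixing topological Markov chain, {\rm (SP)} holds for
every sequence of cylinders whose defining intervals are pairwise nested up to
a bounded error.
\end{theorem}

The idea of Chernov and Kleinbock is to bound $R_{mn}$ by a factor that is
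exponentially small in $|m-n|$, times the measure of just {\em one} of the two
targets. Such a bound is useful even when the targets are tiny and the times
are close, and it sums to (SP) at once. Our proof is built on the same idea,
but it faces two obstacles. First, $f_a$ is not uniformly expanding and the
density of $\mu_a$ is unbounded. Second, a statement about $\mu_a$-almost every
point says nothing about the point $0$. The only available randomness is that
of $a$, and every $a$ comes with its own invariant measure.

The second obstacle is familiar from the study of Birkhoff sums along the
critical orbit. Benedicks and Carleson \cite{BC} proved that $c_n(a)$ is
equidistributed with respect to $\mu_a$ for a set of parameters of positive
measure. Avila and Moreira \cite{AM2} proved it for a.e.~$a\in\cN$. Schnellmann
\cite{Sc} established an almost sure invariance principle for families of
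piecewise expanding maps. For quadratic maps, the strongest result of this kind
known to us is due to Aspenberg, Baladi and Persson.

\begin{theorem}[\cite{ABP}]\label{tmABP}
Let $a_*$ be a transversal mixing Misiurewicz parameter, and $\varphi$ a
H\"older function with nonzero asymptotic variance at $a_*$. On a set of
parameters of positive measure near $a_*$, the centered and normalized sums of
$\varphi(c_n(a))$ satisfy the almost sure invariance principle with error
$O(N^{2/5+\eps})$.
\end{theorem}

Our method also gives this principle on a subset of $\cN$ of full measure.

\section{Statement of results}

Our first theorem, with $y=0$, answers the question raised above.

\begin{theorem}\label{tm1}
Let $y\in{\mathbb R}$ and let $\delta_n$ decrease to zero. For a.e.~$a\in\cN$
such that $y$ lies in the support of $\mu_a$ (for $y=0$ this is no
restriction), the inequality
$$
   |f_a^n(0)-y|<\delta_n
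$$
has infinitely many solutions if and only if $\sum\delta_n=\infty$. In that
case the number of solutions $n\le N$ is asymptotic to
$2\rho_a(y)\sum_{n\le N}\delta_n$, where
$$
   \rho_a(y):=\lim_{\delta\to0}\frac{\mu_a(y-\delta,y+\delta)}{2\delta}
   \in(0,\infty)\,.
$$
\end{theorem}

For general targets we must take renormalization into account. For
a.e.~$a\in\cN$ the support $X_a$ of $\mu_a$ consists of $p=p(a)$ disjoint
intervals, which $f_a$ permutes cyclically, and $f_a^p$ is mixing on each of
them. Let $X_{a,n}$ be the interval that contains $c_n(a)$, and $\mu_{a,n}$ the
normalized restriction of $\mu_a$ to it. Both depend only on $n$ modulo $p$.
Given intervals $I_n\subset{\mathbb R}$, we set
$$
   S_N(a):=\#\{n\le N:\,c_n(a)\in I_n\}\,,
$$
$$
   E_N(a):=\sum_{n=1}^N\mu_{a,n}(I_n)\,,\qquad
   L_N:=2+\sum_{n=1}^N|I_n|\,.
$$

\begin{theorem}\label{tm2}
Let $\{I_n\}$ be any sequence of intervals and $\eps>0$. For a.e.~$a\in\cN$,
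\begin{equation}\label{main}
   S_N(a)=E_N(a)+O\big(L_N^{1/2}\log^{2+\eps}L_N\big)\,.
\end{equation}
For a.e.~$a\in\cN$ such that $\liminf_n{\rm dist}(I_n,\partial X_a)>0$, one can
replace $L_N$ by $2+E_N(a)$. For those parameters $S_N(a)$ is bounded if
$E_N(a)$ is bounded, and $S_N(a)/E_N(a)\to1$ otherwise.
\end{theorem}

\noindent{\bf Examples}.\\
{\bf 1}. For a.e.~$a\in\cN$ the inequality $|c_n(a)|<1/(n\log n)$ has
$(2\rho_a(0)+o(1))\log\log N$ solutions $n\le N$, while
$n(\log n)^{1+\eps}|c_n(a)|\to\infty$.\\
{\bf 2}. If $I_n=I$ for all $n$, then
$S_N(a)=N\mu_a(I)+O(N^{1/2}\log^{2+\eps}N)$. For the quadratic family this
adds a rate to the equidistribution theorem of \cite{AM2}, which we do not use.
\medskip

Next, let $\varphi$ be a H\"older continuous function on $[-2,2]$, and put
$$
  \sigma_a^2:=\lim_{N\to\infty}\frac1N\int\Big(\sum_{n=1}^N\varphi\circ f_a^n
  -N\mu_a(\varphi)\Big)^2d\mu_a\,.
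$$

\begin{theorem}\label{tm3}
Equip $\cN$ with normalized Lebesgue measure. On an extension of this
probability space there is a standard Brownian motion $W$ such that, almost
surely and for every $\eps>0$,
$$
   \sum_{n=1}^N\varphi(c_n(a))=N\mu_a(\varphi)+\sigma_aW(N)+O(N^{3/8+\eps})\,.
$$
In particular, for a.e.~$a\in\cN$,
$$
   \limsup_{N\to\infty}\frac{\sum_{n\le N}\varphi(c_n(a))-N\mu_a(\varphi)}
   {\sqrt{2N\log\log N}}=\sigma_a\,.
$$
\end{theorem}

\noindent{\bf Remarks}.\\
{\bf 1}. Monotonicity in Theorem~\ref{tm1} serves only to remove the period.
For $y=0$ and an arbitrary sequence $\delta_n\to0$, the proof gives the
criterion $\sum_n\delta_{p(a)n}=\infty$.\\
{\bf 2}. The exceptional parameters in Theorem~\ref{tm2} must depend on the
targets, since for a given $a$ one can center very short intervals at the
points $c_n(a)$.
\medskip

In Section~\ref{secone} we prove a bound of the Chernov-Kleinbock type for a
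single map (Lemma~\ref{lmCK}). The one target that appears in it is measured
with a weight that is singular along the critical orbit. In
Section~\ref{secpar} we carry this bound over to the parameter. The
singularities move with $a$ while the targets do not, so the weight averages
out. No parameters have to be excluded in the process. We start from the set
supplied by Theorem~\ref{tmAM} and stop subdividing a parameter interval as
soon as it misses that set.

Several ingredients have earlier sources. Lemma~\ref{lmdist} is a distortion
estimate of the kind used in \cite{BC,Ts,GS}. Estimating densities by sums over
the critical orbit goes back to \cite{NvS,No,KN}. The comparison of an orbit
with its conditional expectations was suggested by \cite{HS}. The use of blocks
and of Skorokhod's embedding follows \cite{PS,Sc,ABP}.

\section{Proofs for a single map}\label{secone}

Put $D_n(a):=(f_a^{n-1})'(a)$ for $n\ge1$. Then $D_1=1$ and $D_{n+1}=-2c_nD_n$.
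Since $c_{n+1}'=1-2c_nc_n'$, we have
\begin{equation}\label{cprime}
   c_n'(a)=D_n(a)\sum_{j=1}^nD_j(a)^{-1}\,.
\end{equation}
We discard the countably many $a$ for which the critical orbit is finite or
some $c_n'(a)$ vanishes. For almost every remaining $a\in\cN$ there are $C>0$
and $\theta\in(0,1)$ such that the following known facts hold. We omit the
index $a$ when it is fixed.
\medskip

\noindent{\bf Fact 1} \ $|D_n|\ge C^{-1}\theta^{-n}$ and
$|c_n|\ge C^{-1}n^{-2}$ for all $n\ge1$.
\smallskip

\noindent{\bf Fact 2} \ $C^{-1}\le|c_n'/D_n|\le C$ for all $n\ge1$.
\smallskip

\noindent{\bf Fact 3} \ The endpoints of the intervals $X_i$ are
$c_1,\ldots,c_{2p}$, and ${\rm dist}(c_{2p+1},\partial X)\ge C^{-1}$. For all
Borel sets $E\subset X_i$ one has $C^{-1}|E|\le\mu_i(E)\le C|E|^{1/3}$.
\smallskip

\noindent{\bf Fact 4} \ A subinterval of $[c_2,c_1]$ on which $f^k$ is monotone
has length at most $C\theta^k$.
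\smallskip

\noindent{\bf Fact 5} \ If $\phi$ is Lipschitz and $\psi$ is bounded and
measurable, then
$$
   |\mu_i(\phi\cdot\psi\circ f^k)-\mu_i(\phi)\mu_{i+k}(\psi)|
   \le C\theta^k\|\phi\|_{\rm Lip}\|\psi\|_\infty\,.
$$

Fact 1 is contained in Theorem~\ref{tmAM}. The others are consequences of its
first inequality, the Collet-Eckmann condition. Levin \cite{Le} proved that
$\sum_jD_j^{-1}\ne0$ whenever this series converges absolutely, and with
(\ref{cprime}) this gives Fact 2. For the structure of the support see
\cite[Chapter V]{MS}. The density is bounded below on the support by \cite{Ke}
and belongs to $L^{3/2}$ by \cite{NvS}, which gives Fact 3. For Fact 4 see
\cite{NS}. Fact 5 is the exponential decay of correlations \cite{KN,BLS},
applied to $f^p$ on $X_0$.

These conditions are Borel in $a$. Indeed, $\mu_a$ is the weak limit of the
averaged images of normalized Lebesgue measure on $[c_2,c_1]$, and Facts 3 and
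5 can be tested on countably many sets and functions. So, up to a null set,
$\cN$ is a countable disjoint union of Borel sets $G\subset[1,2)$ on each of
which $p$, $C$ and $\theta$ are constant. {\em From now on we fix one such
$G$.} The letters $C>0$ and $\theta\in(0,1)$ will denote constants that depend
only on $G$ (and on $\varphi$, where it occurs) and may change from line to
line.

Approximating the indicator of an interval $A$ by Lipschitz functions, we get
from Facts 3 and 5 that, for all Borel sets $E$,
\begin{equation}\label{mix}
   |\mu_i(A\cap f^{-k}E)-\mu_i(A)\mu_{i+k}(E)|\le C\theta^k\,.
\end{equation}
Put $M_n(b):=\max_{j\le n}|D_j(b)|$, so that $1\le M_n(b)\le4^n$.

\begin{lemma}\label{lmdist}
There is a $\kappa\in(0,1)$ such that the following holds. Let $b\in G$,
$0<s\le\kappa n^{-3}$, and let $a$ and $x$ lie within $s/M_n(b)$ of $b$. Then
for $1\le j\le n$ we have $|f_a^{j-1}(x)-c_j(b)|\le Cs$, and the ratios
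$$
   (f_a^{j-1})'(x)/D_j(b)\qquad{\rm and}\qquad c_j'(a)/c_j'(b)
$$
equal $1+O(n^3s)$ and lie in $[1/2,2]$. Furthermore,
\begin{equation}\label{MD}
   |D_n(b)|\ge M_n(b)\exp(-C\log^22n)\,.
\end{equation}
\end{lemma}

{\em Proof}. Here $c_j$, $D_j$ and $M_n$ are evaluated at $b$. The differences
$u_j=f_a^{j-1}(x)-c_j$ satisfy $u_{j+1}=a-b-(2c_j+u_j)u_j$, so
\begin{equation}\label{rec}
   \Big|\frac{u_{j+1}}{D_{j+1}}\Big|\le
   \Big|\frac{u_j}{D_j}\Big|\Big(1+\Big|\frac{u_j}{c_j}\Big|\Big)
   +\frac{s}{M_n|D_{j+1}|}\,.
\end{equation}
Let $C_1=2\sup_G\sum_j|D_j|^{-1}$. We claim that $|u_j/D_j|\le C_1s/M_n$ for
$j\le n$. This is clear for $j=1$. If it holds for all indices $l\le j$, then
$|u_l|\le C_1s$ for these indices, and by Fact 1
$$
   \sum_{l\le j}|u_l/c_l|\le Cn^3s\le1/2
$$
when $\kappa$ is small. Iterating (\ref{rec}) now gives the claim for $j+1$.

The first ratio in the lemma equals $\prod_{l<j}(1+u_l/c_l)=1+O(n^3s)$. Taking
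$x=a$ gives $D_j(a)=D_j(b)(1+O(n^3s))$. The bound for the second ratio then
follows from (\ref{cprime}) and Facts 1 and 2. We decrease $\kappa$ so that
both ratios lie in $[1/2,2]$.

To prove (\ref{MD}), let $V=[b-\kappa n^{-3}/M_n,\,b]\subset[c_2,c_1]$ and
choose $j\le n$ with $|D_j|=M_n$. The interval $f_b^{j-1}(V)$ has length at
least $\kappa n^{-3}/2$, and $f_b^{n-j}$ is monotone on it. So
$n-j\le C\log2n$ by Fact 4, while $|D_n|\ge M_n(Cn^2)^{-(n-j)}$ by Fact 1.
$\Box$\medskip

We write $r_n(b):=\kappa n^{-3}/M_n(b)$ for the largest radius allowed in this
lemma.

In the rest of this section $a\in G$ is fixed. The role of cylinders will be
played by intervals of monotonicity. Let $\nu$ be normalized Lebesgue measure
on $X_0$. By Fact 3, $\nu\le C\mu_0$. Since Lipschitz functions are dense in
$L^1(\mu_0)$, Fact 5 shows that $f^N_*\nu-\mu_N\to0$ in total variation.

The turning points of $f^N$ cut $X_0$ into open intervals. We drop the first
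and the last of them, whose lengths tend to zero by Fact 4, and call the others
{\sl branches} of order $N$. For a branch $H$, let $g_H$ be the density of
$f^N_*(\nu|_H)$, set to zero outside $f^N(H)$. For $y\in f^N(H)$ let $d_H(y)$
be the distance from $y$ to the nearer endpoint of $f^N(H)$. Since $f$ has
negative Schwarzian derivative, $g_H^{-1/2}$ is positive and concave on
$f^N(H)$. This gives the Koebe inequality
\begin{equation}\label{koebe}
   |(\log g_H)'(y)|\le2/d_H(y)\,.
\end{equation}

\begin{lemma}\label{lmK}
There are $\eta,\lambda\in(0,1)$, depending only on $G$, such that the weight
$$
   K_a(y):=\sum_{j=1}^\infty\lambda^j|y-c_j(a)|^{\eta-1}
$$
has the following property. For every $N$, every sum $h=\sum_Hw_Hg_H$ over the
branches of order $N$ with $|w_H|\le1$, and all $y\neq z$,
\begin{equation}\label{reg}
   |h(y)|\le CK_a(y)\,,\qquad
   |h(y)-h(z)|\le C|y-z|^\eta\big(K_a(y)+K_a(z)\big)\,.
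\end{equation}
\end{lemma}

{\em Proof}. Consider a subinterval of $[c_2,c_1]$ with one endpoint at $0$,
which $f^j$ maps monotonically onto an interval of length $d$. Its length $v$
is at most $C\theta^j$ by Fact 4. Its image under $f$ is $[a-v^2,a]$, so
Lemma~\ref{lmdist} gives $d\ge\frac12|D_j|\min\{v^2,r_j(a)\}$, whence
$v^2\le Cj^34^jd$. Take a geometric mean of the two bounds for $v$, with a
small weight on the second one. We obtain $\eta,\lambda\in(0,1)$ such that
\begin{equation}\label{v}
   v^{1/3}\le C\lambda^jd^{2\eta}\,.
\end{equation}

Now fix $y$. If $y\in f^N(H)$, then the nearer endpoint of $f^N(H)$ is the
image of an endpoint $e$ of $H$, and $f^{N-j}(e)=0$ for some $1\le j\le N$. We
then say that $H$ has type $j$, breaking ties arbitrarily. In this case
$d_H(y)=|y-c_j|=:d$. Let $H'\subset H$ be the interval that $f^N$ maps onto the
segment between $y$ and $c_j$. By (\ref{koebe}), $g_H(y)\le C\nu(H')/d$. The
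interval $f^{N-j}(H')$ is of the kind considered above. So, for all $H$ of type
$j$, the disjoint intervals $H'$ lie in $f^{-(N-j)}[-v,v]$ for one $v$
satisfying (\ref{v}). The $\nu$-measure of this set is at most
$C\mu_{N-j}[-v,v]\le Cv^{1/3}$. Therefore
$$
   \sum_{H\ {\rm of\ type}\ j}g_H(y)\le C\lambda^j|y-c_j|^{2\eta-1}\,.
$$
Put $\tilde g_H=g_Hd_H^{-\eta}$ on $f^N(H)$, and $\tilde g_H=0$ elsewhere.
Summing over $j$ gives $\sum_H\tilde g_H\le CK_a$. Since $d_H\le4$, the first
bound in (\ref{reg}) follows.

For the second bound it is enough to check that
$$
   |g_H(y)-g_H(z)|\le C|y-z|^\eta\big(\tilde g_H(y)+\tilde g_H(z)\big)\,.
$$
Set $d_H=0$ outside $f^N(H)$. If $|y-z|\le\frac12\max\{d_H(y),d_H(z)\}$, the
inequality follows from (\ref{koebe}). Otherwise
$g_H\le(2|y-z|)^\eta\tilde g_H$ at both points. $\Box$\medskip

We will use three elementary properties of the weight:
\begin{equation}\label{Kprop}
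   \inf_{[-2,2]}K_a\ge C^{-1},\qquad \int_{-2}^2K_a\le C,\qquad
   \frac1{2\delta}\int_{y-\delta}^{y+\delta}K_a\le CK_a(y)\,.
\end{equation}
The last one is checked term by term, separately for $|y-c_j|\ge2\delta$ and
for $|y-c_j|<2\delta$.

As $N\to\infty$ with $N\equiv i$ modulo $p$, the sum $\sum_Hg_H$ converges in
$L^1$ to the density $\rho_i$ of $\mu_i$. Hence $\rho_i$ also satisfies
(\ref{reg}) outside a null set. In particular,
\begin{equation}\label{muK}
   \mu_i(E)\le C\int_EK_a\,.
\end{equation}

The next lemma is our analogue of \cite[Lemma 3.1]{CK}. Unlike (\ref{mix}), its
right hand side shrinks together with the target $E$.

\begin{lemma}\label{lmCK}
For every interval $A$, every Borel set $E$ and all $i,k\ge0$,
$$
   \mu_i(A\cap f^{-k}E)-\mu_i(A)\mu_{i+k}(E)\le C\theta^k\int_EK_a\,.
$$
\end{lemma}

{\em Proof}. Let $N\to\infty$ with $N\equiv i+k$ modulo $p$. Let $\cal H$ be
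the family of branches $H$ of order $N$ for which $f^{N-k}(H)$ meets $A$, and
put
$$
   h=\sum_{H\in\cal H}g_H-\mu_i(A)\sum_Hg_H\,.
$$
By Fact 4, the intervals $f^{N-k}(H)$, $H\in\cal H$, lie in the
$C\theta^k$-neighborhood $A^+$ of $A$. Since $f_*^{N-k}\nu\to\mu_i$ in total
variation, we have, uniformly in $E$,
$$
   \mu_i(A\cap f^{-k}E)-o(1)\le\int_Eh+\mu_i(A)\mu_{i+k}(E)
   \le\mu_i(A^+\cap f^{-k}E)+o(1)\,.
$$
By Fact 3 and (\ref{mix}), the second inequality shows that for large $N$ the
integral of $h$ over any Borel set is at most $C\theta^k$. Apply this to
$[y-\delta,y+\delta]$ with $\delta=\theta^{k/2}$. Then (\ref{reg}) and
(\ref{Kprop}) give, for $y\in[-2,2]$,
$$
   h(y)\le C\theta^k/\delta+C\delta^\eta K_a(y)\le C\theta^{\eta k/2}K_a(y)\,.
$$
Outside $[-2,2]$ the function $h$ vanishes. It remains to integrate over $E$
and use the first inequality. $\Box$\medskip

We also need (\ref{mix}) with Lebesgue measure as the initial distribution.

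\begin{lemma}\label{lmLeb}
For every interval $A\subset X_i$ and every Borel set $E$,
$$
   \big|\,|A\cap f^{-k}E|-|A|\,\mu_{i+k}(E)\,\big|\le C\theta^k\,.
$$
\end{lemma}

{\em Proof}. Cut $A$ into $q$ equal intervals $A_l$. Let $\psi$ equal
$|A_l|/\mu_i(A_l)$ on $A_l$ and vanish outside $A$. Then $\mu_i(\psi)=|A|$, and
$\psi\le C$ by Fact 3. By (\ref{reg}) for $\rho_i$,
$$
   \int_A|1-\psi\rho_i|\le C\sum_l\frac1{|A_l|}\int_{A_l}\int_{A_l}
   |\rho_i(y)-\rho_i(z)|\,dy\,dz\le Cq^{-\eta}\,.
$$
Applying (\ref{mix}) to each $A_l$, we see that the quantity in the lemma is at
most $Cq^{-\eta}+Cq\theta^k$. Take $q=\lceil\theta^{-k/2}\rceil$. $\Box$

\section{Proofs for the critical orbit}\label{secpar}

Our probability space is now $\Omega=[1,2)$ with Lebesgue measure. We call a
quantity {\sl negligible} if it is $O(n^{-\gamma})$ for every $\gamma$,
uniformly in the parameters and intervals involved. Put $s_n=\exp(-\log^2n)$.
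We only consider $n\ge n_0$, where $n_0$ is large and depends on $G$. In
particular $s_n<\kappa n^{-3}$.
\medskip

\noindent{\bf Partitions}. Let $\cP_n$ be the family of maximal half-open
dyadic intervals $J\subset\Omega$ that contain a point $b\in G$ with
$|J|\le s_n/M_n(b)$. For each $J\in\cP_n$ we choose one such point and call it
$a_J$. By maximality, $|J|>s_n/(2M_n(a_J))$. The intervals of $\cP_n$ are
disjoint and finite in number, and their union $U_n$ contains $G$. By
Lemma~\ref{lmdist},
\begin{equation}\label{osc}
   |c_j(J)|\le Cs_n\qquad{\rm for}\ \ J\in\cP_n,\ \ j\le n\,.
\end{equation}

Since $s_n/M_n(b)$ decreases with $n$, every interval of $\cP_{n+1}$ lies in an
interval of $\cP_n$. Let $\cF_n$ be the $\sigma$-algebra generated by $\cP_n$
and by all Borel subsets of $\Omega\setminus U_n$. These $\sigma$-algebras
increase. Conditioning on $\cF_n$ replaces a function by its mean on each
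$J\in\cP_n$ and leaves it unchanged outside $U_n$.

\begin{lemma}\label{lmtr}
Let $J\in\cP_n$ and $n+\log^3n\le l\le m\le n+\sqrt n$. Let each of $\phi,\psi$
be the indicator of an interval, or the constant $1$, or the function
$\varphi$. Then for {\em every} $b\in J\cap G$ the difference
$$
   \frac1{|J|}\int_J\phi(c_l(a))\,\psi(c_m(a))\,da
   -\mu_{b,l}\big(\phi\cdot\psi\circ f_b^{m-l}\big)
$$
is negligible.
\end{lemma}

{\em Proof}. Let $a$ be uniformly distributed in $J$, and put $A=c_n(J)$. We
apply Lemma~\ref{lmdist} at $a_J$ with $s=s_n$. It shows that the law of
$c_n(a)$ differs negligibly, in total variation, from the uniform law on $A$.
It also shows that $D_j(b)/D_j(a_J)\in[1/2,2]$ for $j\le n$. Hence, by Fact 2,
$|A|$ is comparable to $s_n|D_n(b)|/M_n(b)$. By (\ref{MD}),
$$
   |A|\ge\exp(-C\log^2n)\,.
$$

Next we check that $A\subset X_{b,n}$. Let $V$ be the $r_n(b)$-neighborhood of
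$b$. By Lemma~\ref{lmdist}, $f_b^{2p}(V)$ lies within $Cn^{-3}$ of
$c_{2p+1}(b)$, so it is contained in $X_{b,2p+1}$ by Fact 3. Therefore
$f_b^{n-1}(V)\subset X_{b,n}$. This image contains the neighborhood of $c_n(b)$
of radius $r_n(b)|D_n(b)|/2$. That neighborhood contains $A$, because
$c_n(b)\in A$ and $s_n=o(n^{-3})$.

Put $x_j=f_b^{j-n}(c_n(a))$ for $j\ge n$. Since $\theta^{l-n}/|A|$ is
negligible, Lemma~\ref{lmLeb} shows that the law of $x_l$ differs negligibly
from $\mu_{b,l}$ in total variation. So the lemma is true with $x_l,x_m$ in
place of $c_l(a),c_m(a)$.

Both $x_j$ and $c_j(a)$ stay in $[-2,2]$, and $x_n=c_n(a)$. Thus
$$
   |c_{j+1}(a)-x_{j+1}|\le4|c_j(a)-x_j|+|J|\,.
$$
By Fact 1, $|J|\le C\theta^n$. So for $j\le n+\sqrt n$ the distance
$|c_j(a)-x_j|$ is at most $C4^{\sqrt n}\theta^n$, which is negligible. This is
enough for the function $\varphi$. An indicator takes the same value at both
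points unless $x_j$ is that close to an endpoint of the interval. For $j=l,m$
this has negligible probability, by Fact 3. $\Box$

\begin{lemma}\label{lmav}
For every $y$ we have $\int_GK_a(y)\,da\le C$. For every interval
$I\subset[-2,2]$ the sum
$$
   \sum_{J\in\cP_n}|J|\int_IK_{a_J}(y)\,dy
$$
is at most $C|I|$ plus a negligible term.
\end{lemma}

{\em Proof}. Let $O_j$ be the union of the intervals
$V=(b-r_j(b),b+r_j(b))$ over all $b\in G$. On each of them $c_j$ is monotone
and $|c_j'|$ is comparable to $|D_j(b)|$. Hence, by (\ref{MD}),
$$
   \int_V|y-c_j(a)|^{\eta-1}da\le C|V|\,\big(r_j(b)|D_j(b)|\big)^{\eta-1}
   \le|V|\exp(C\log^22j)\,.
$$
Every compact subset of $O_j$ can be covered by such intervals with
multiplicity at most two. Consequently
\begin{equation}\label{avg}
   \sum_{j\ge1}\lambda^j\int_{O_j}|y-c_j(a)|^{\eta-1}da
   \le C\sum_{j\ge1}\lambda^j\exp(C\log^22j)\le C\,.
\end{equation}
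Since $G\subset O_j$, the first claim follows.

In the second claim, the terms of $K_{a_J}$ with $j>n$ contribute
$O(\lambda^n)$. If $j\le n$, then $J\subset O_j$, and by (\ref{osc}) every
$a\in J$ satisfies
$$
   \int_I|y-c_j(a_J)|^{\eta-1}dy\le\int_I|y-c_j(a)|^{\eta-1}dy+Cs_n^\eta\,.
$$
We integrate over $a\in J$, sum over $J$ and $j$, and apply (\ref{avg}).
$\Box$\medskip

\noindent{\bf Blocks}. Starting from $n_0$, put
$n_{t+1}=n_t+\lceil n_t^{1/4}\rceil$. Let $B_t$ be the set of integers in
$(n_t,n_{t+1}]$, and let $\EE_t$ denote the conditional expectation given
$\cF_{n_t}$. Lemma~\ref{lmtr} with $n=n_{t-1}$ applies to all $l\le m$ in
$B_t$.

We use (SP) in the form of the following theorem of G\'al and Koksma \cite{GK}.
If $\int(Y_{k+1}+\cdots+Y_l)^2\le C(l-k)$ for all $0\le k<l$, then
$Y_1+\cdots+Y_l=O(l^{1/2}\log^{3/2+\eps}l)$ almost everywhere.
\medskip

{\em Proof of Theorem~\ref{tm2}}. We may assume that $I_n\subset[-2,2]$. Let
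$\chi_n(a)$ be the indicator of the event $c_n(a)\in I_n$. For $n\in B_t$,
$t\ge1$, put
$$
   \xi_n=\EE_{t+1}\chi_n-\EE_{t-1}\chi_n\,.
$$

Step 1. We show that for a.e.~$a\in G$
\begin{equation}\label{step1}
   \sum_{n>n_1}\big|\chi_n(a)-\mu_{a,n}(I_n)-\xi_n(a)\big|<\infty\,.
\end{equation}
By Lemma~\ref{lmtr} with $b=a$, the difference
$\EE_{t-1}\chi_n(a)-\mu_{a,n}(I_n)$ is negligible on $G$. If
$\chi_n(a)\ne\EE_{t+1}\chi_n(a)$, then $a$ lies in an interval of
$\cP_{n_{t+1}}$ on which $\chi_n$ is not constant. By (\ref{osc}), $c_n(a)$ is
then within $Cs_n$ of an endpoint of $I_n$. The set of $a\in U_{n_{t-1}}$ with
this property has negligible measure, by Lemma~\ref{lmtr} and Fact 3. The
convergence part of the Borel-Cantelli lemma now gives (\ref{step1}).

Step 2. We define a clock that depends on the parameter. For $n\in B_t$,
$t\ge1$, put
$$
   v_n(a)=n^{-2}+\int_{I_n}K_{a_J}(y)\,dy\qquad
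   {\rm if}\ \ a\in J\in\cP_{n_{t-1}}\,,
$$
and $v_n=0$ outside $U_{n_{t-1}}$. Let $V_N=\sum_{n_1<n\le N}v_n$. Note that
$v_n\le C$, and that $V_n$ is $\cF_{n_{t-1}}$-measurable for $n\in B_t$. By
Lemma~\ref{lmtr}, $\mu_{a,n}(I_n)$ differs negligibly from $\mu_{a_J,n}(I_n)$
when $a\in J\cap G$. So (\ref{muK}) gives
\begin{equation}\label{Ev}
   \mu_{a,n}(I_n)\le Cv_n(a)\qquad{\rm for}\ \ a\in G\,.
\end{equation}
By Lemma~\ref{lmav}, $\int V_N\,da\le CL_N$. Hence
$\sup\{V_N:\,L_N\le2^k\}$ exceeds $2^kk^{1+\eps}$ on a set of measure
$O(k^{-1-\eps})$. It follows that almost everywhere
\begin{equation}\label{VL}
   V_N=O(L_N\log^{1+\eps}L_N)\,.
\end{equation}

Step 3. We verify (SP) with respect to this clock. Let $J\in\cP_{n_{t-1}}$. By
Lemmas~\ref{lmtr} and~\ref{lmCK}, for $m\le n$ in $B_t$ the covariance of
$\chi_m$ and $\chi_n$ on $J$ is at most
$$
   C\theta^{n-m}\int_{I_n}K_{a_J}
$$
plus a negligible term. Summing first over $m$, we find that for every
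$B\subset B_t$
\begin{equation}\label{varJ}
   {\rm Var}_J\Big(\sum_{n\in B}\chi_n\Big)\le C\sum_{n\in B}v_n|_J\,.
\end{equation}
Given integers $0\le k<l$, let $\one_n$ be the indicator of $\{k<V_n\le l\}$,
and put $F_t=\sum_{n\in B_t}\one_n\chi_n$. Since $\one_n$ is
$\cF_{n_{t-1}}$-measurable,
$$
   Y^{(t)}:=\sum_{n\in B_t}\one_n\xi_n=\EE_{t+1}(F_t-\EE_{t-1}F_t)\,.
$$
The function $F_t-\EE_{t-1}F_t$ vanishes outside $U_{n_{t-1}}$. So
(\ref{varJ}) implies
$$
   \int\big(Y^{(t)}\big)^2da\le\sum_{J\in\cP_{n_{t-1}}}|J|\,{\rm Var}_J(F_t)
   \le C\int\sum_{n\in B_t}\one_nv_n\,da\,.
$$
The $Y^{(t)}$ with even $t$ are martingale differences, and so are those with
odd $t$. Also $\sum_n\one_nv_n\le l-k+C$ everywhere. Therefore the series
$Y_{k,l}=\sum_tY^{(t)}$ converges almost everywhere and in $L^2$, and
$$
   \int Y_{k,l}^2\,da\le C(l-k)\,.
$$
Since $Y_{k,l}=Y_{k,k+1}+\cdots+Y_{l-1,l}$, the G\'al-Koksma theorem gives,
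almost everywhere,
\begin{equation}\label{GK}
   Y_{0,l}=O(l^{1/2}\log^{3/2+\eps}l)\,.
\end{equation}

Step 4. Let $a\in G$ lie outside the null sets above. Suppose first that
$V_N(a)$ is bounded by an integer $l$. Then $E_N(a)$ is bounded by (\ref{Ev}),
and the series $\sum_t\sum_{n\in B_t}\xi_n(a)=Y_{0,l}(a)$ converges. By
(\ref{step1}), $S_N(a)$ is bounded as well, and (\ref{main}) holds.

Otherwise let $N_l$ be the last $N$ with $V_N(a)\le l$. By (\ref{step1}),
$$
   S_{N_l}-E_{N_l}=Y_{0,l}+O(1)\,.
$$
We have $V_{N_l}>l-C$, so $E_{N_{l+1}}-E_{N_l}\le C$ by (\ref{Ev}). Both $S_N$
and $E_N$ are non-decreasing. Hence (\ref{GK}) yields
$S_N-E_N=O(V_N^{1/2}\log^{3/2+\eps}V_N)$. Together with (\ref{VL}) this proves
(\ref{main}), since $\eps$ and $G$ are arbitrary.

Step 5. Apply (\ref{main}) to the countably many sequences $\{I_n\cap Q_n\}$,
where $\{Q_n\}$ is a periodic sequence of intervals with rational endpoints.
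Let $a$ be typical for all of them, and let
$\liminf_n{\rm dist}(I_n,\partial X_a)>0$. We can choose $Q_n\subset X_{a,n}$,
of period $p(a)$, so that $I_n\cap Q_n=I_n\cap X_{a,n}$ for all large $n$.
Replacing $I_n$ by $I_n\cap Q_n$ changes $S_N(a)$ and $E_N(a)$ by $O(1)$, and
$|I_n\cap Q_n|\le C\mu_{a,n}(I_n)$ by Fact 3. This proves the second part of
the theorem. $\Box$\medskip

{\em Proof of Theorem~\ref{tm1}}. By Lemma~\ref{lmav}, $K_a(y)<\infty$ for
a.e.~$a\in G$. For such $a$ the point $y$ is not among $c_1,c_2,\ldots$, so if
$y\in X_a$, then $y$ is an interior point of some $X_{a,i}$. Let
$\delta/2\le\delta'\le\delta$. By (\ref{reg}) and (\ref{Kprop}), the means of
$\rho_i$ over $(y-\delta,y+\delta)$ and over $(y-\delta',y+\delta')$ differ by
at most $C\delta^\eta K_a(y)$. Hence the limit $\rho_a(y)$ exists and is
finite. It is positive by Fact 3.

Let $I_n=(y-\delta_n,y+\delta_n)$. For large $n$ we have
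$\mu_{a,n}(I_n)=(2p\rho_a(y)+o(1))\delta_n$ if $n\equiv i$ modulo $p$, and
$\mu_{a,n}(I_n)=0$ otherwise. By monotonicity,
$$
   p\sum_{n\le N,\ n\equiv i}\delta_n=\sum_{n\le N}\delta_n+O(1)\,.
$$
The second part of Theorem~\ref{tm2} completes the proof. $\Box$\medskip

{\em Proof of Theorem~\ref{tm3}}. Put
$$
   \Gamma_a(i,k)=\mu_{a,i}(\varphi\cdot\varphi\circ f_a^k)
   -\mu_{a,i}(\varphi)\mu_{a,i+k}(\varphi)\,.
$$
Approximating $\varphi$ by Lipschitz functions in Fact 5 gives
$|\Gamma_a(i,k)|\le C\theta^k$ on $G$. Hence
$$
   \sigma_a^2=\frac1p\sum_{i\ {\rm mod}\ p}
   \Big(\Gamma_a(i,0)+2\sum_{k\ge1}\Gamma_a(i,k)\Big)\,,
$$
and the variance of $\sum_{k<\ell}\varphi\circ f_a^k$ under each $\mu_{a,i}$ is
$\sigma_a^2\ell+O(1)$. Cut the series at $k=n^{1/4}$ and apply
Lemma~\ref{lmtr}. We see that $\sigma_a^2-\sigma_{a_J}^2$ is negligible for
$J\in\cP_n$ and $a\in J\cap G$. By subdividing the sets $G$ at the outset, we
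may assume that either $\sigma_a=0$ on $G$ or $\sigma_a\ge C^{-1}$ on $G$.

We will use a standard consequence of the martingale convergence theorem and
Kronecker's lemma. Martingale differences with second moments $O(t^\gamma)$,
$\gamma\ge0$, have partial sums $O(T^{(1+\gamma)/2+\eps})$ almost surely. Note
that $n_t$ is of order $t^{4/3}$ and $\#B_t$ is of order $t^{1/3}$. If
$N\in B_T$, then $T$ is of order $N^{3/4}$.

Write $\sum_{n\in B_t}\varphi(c_n)=Z_t'+Z_t$, where $Z_t'$ consists of the
first $\lceil\log^3n_t\rceil$ terms, and put
$$
   \Delta_t=\EE_{t+1}Z_t-\EE_tZ_t\,,\qquad
   \Delta_t'=\EE_{t+1}Z_t'-\EE_{t-1}Z_t'\,.
$$
By (\ref{osc}), the operator $\EE_{t+1}$ changes $Z_t$ and $Z_t'$ negligibly.
Lemma~\ref{lmtr} evaluates $\EE_tZ_t$ and $\EE_{t-1}Z_t'$ on $G$, and
$\sum_{n\le N}\mu_{a,n}(\varphi)=N\mu_a(\varphi)+O(1)$. So for $a\in G$ and
$N\in B_T$,
\begin{equation}\label{dec}
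   \sum_{n\le N}\varphi(c_n(a))-N\mu_a(\varphi)
   =\sum_{t=1}^T(\Delta_t+\Delta_t')+O(N^{1/4})\,.
\end{equation}
The $\Delta_t'$ of each parity are martingale differences of size
$O(\log^3n_t)$. Their sum is therefore $O(T^{1/2+\eps})=O(N^{3/8+\eps})$ almost
surely.

The martingale difference $\Delta_t$ vanishes outside $U_{n_t}$. On
$J\in\cP_{n_t}$, Lemma~\ref{lmtr} gives
\begin{equation}\label{cv}
   \EE_t\Delta_t^2=\sigma_{a_J}^2\,\#B_t+O(\log^3n_t)\,.
\end{equation}
If $\sigma_a=0$ on $G$, it follows that the sum of the $\Delta_t$ is also
$O(N^{3/8+\eps})$, and any Brownian motion will do.

Otherwise put $\Delta_t^*=\Delta_t/\sigma_{a_J}$ on $J\in\cP_{n_t}$, and
$\Delta_t^*=0$ elsewhere. These are martingale differences, and
$\Delta_t-\sigma_a\Delta_t^*$ is negligible on $G$. Since
$|\Delta_t^*|\le C\#B_t$, formula (\ref{cv}) gives
$\int(\Delta_t^*)^4\le C(\#B_t)^3\le Ct$.

We apply Skorokhod's embedding successively to the conditional laws of
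$\Delta_t^*$ given $\cF_{n_t}$. That is, given $a$, we draw the $t$th stopped
Brownian path conditioned to end at $\Delta_t^*(a)$, independently for
different $t$. We join these paths, and continue with an independent Brownian
motion if their total duration is finite. On an extension of $\Omega$ this
produces a Brownian motion $W$ and times $\tau_t\ge0$ with
$$
   \Delta_1^*+\cdots+\Delta_T^*=W(\tau_1+\cdots+\tau_T)\,.
$$
Given $\cF_{n_t}$ and the earlier paths, $\tau_t$ has mean
$\EE_t(\Delta_t^*)^2$ and second moment at most $C\EE_t(\Delta_t^*)^4$. Hence
$\sum_{t\le T}\big(\tau_t-\EE_t(\Delta_t^*)^2\big)=O(T^{1+\eps})$ almost
surely. By (\ref{cv}), almost surely on $G$,
$$
   \tau_1+\cdots+\tau_T=N+O(N^{3/4+\eps})\,.
$$
The Gaussian tail bound for Brownian increments then gives
$W(\tau_1+\cdots+\tau_T)=W(N)+O(N^{3/8+\eps})$. With (\ref{dec}), this is the
required formula on $G$.

It remains to combine the sets $G$ of positive measure. Conditioned on
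$a\in G$, the law of $W$ is absolutely continuous with respect to Wiener
measure. The two laws therefore agree on the tail $\sigma$-algebra, which is
trivial. By the exact coupling theorem \cite[Chapter 4]{Th}, two processes
whose laws agree on the tail $\sigma$-algebra can be coupled so that they
coincide from some finite time on. So we may replace $W$ by a process that is a
standard Brownian motion conditioned on $a\in G$. Doing this for each $G$ gives
a standard Brownian motion on an extension of $\cN$. $\Box$

\end{document}
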